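\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,array}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{df}{Definition}

\newcommand{\g}{\mathfrak g}
\newcommand{\ah}{\mathfrak a}
\newcommand{\ka}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\ut}{\mathfrak u}
\newcommand{\te}{\mathfrak t}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ab}{\mathsf{Ab}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\ap}{\alpha}
\newcommand{\lb}{\lambda}
\newcommand{\esi}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
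\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hc}{\mathsf h^*}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Chiral rings]{Commutative polarisations and the chiral ring
of a graded Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cachazo--Douglas--Seiberg--Witten conjecture describes the invariants in the ring of
two odd supercommuting elements of a simple Lie algebra $\g$. Kumar extended the problem to
symmetric pairs. We solve it for all periodic gradings of $\g$: the algebra of invariants is
$\BC[S]/(S^{d+1})$ for an explicit $d$. For a symmetric pair $\g=\ka\oplus\p$, the number
$2d$ is the least rank of a nonzero element of $\ka$ acting on $\p$. The proof is case-free.
The relation $S^{d+1}=0$ comes from a commutative polarisation of a Heisenberg algebra.
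\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra with Killing form $(\ ,\ )$, and let
$\g=\bigoplus_{j\in\BZ/m}\g_j$ be the grading defined by an automorphism of order $m\ge1$.
Set $\Lambda=\bigwedge(\g_1^*\oplus\g_{-1}^*)$, where the sum is external. Let
$X\in\Lambda^1\otimes\g_1$ and $Y\in\Lambda^1\otimes\g_{-1}$ be the tautological elements.
The {\it chiral ring} of the grading is
\[
  A=\Lambda/(\text{the coordinates of }[X,X],\ [X,Y],\ [Y,Y]).
\]
The reductive Lie algebra $\g_0$ acts on $A$, and $S=(X,Y)$ is an invariant. The problem is
to describe $A^{\g_0}$.

For $m=1$, this algebra arises in pure $N=1$ supersymmetric gauge theory. Cachazo, Douglas,
Seiberg, and Witten~\cite{cdsw} conjectured that $A^\g=\BC[S]/(S^{\hc})$, where
$\hc=\hc(\g)$ is the dual Coxeter number. The classical series are treated in~\cite{cdsw,wi}
and type $\mathsf G_2$ in~\cite{ek}. Kumar~\cite{ku08} proved uniformly that $S$ generates
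$A^\g$, and the remaining exceptional types are treated by Cederwall and Ferretti~\cite{cf}.

In~\cite{ku09}, Kumar extended the conjecture to the symmetric pairs $\g=\ka\oplus\p$ with
$\p$ irreducible. He proved that $S$ again generates the invariants. To our knowledge, the
order of nilpotency of $S$ has remained open in that setting. We determine it, and we do so
for all periodic gradings.

\begin{thm}\label{thm:main}
For any periodic grading of $\g$, one has $A^{\g_0}=\BC[S]/(S^{d+1})$. If all Kac
coordinates of the grading are at most $1$, then
\begin{equation}\label{eq:d}
  d=\tfrac12\min\{\dim[z,\g_1]\mid 0\ne z\in\g_{-2}\}.
\end{equation}
Otherwise $d=0$.
\end{thm}

The condition on the Kac coordinates always holds if $m\le2$. For $m=1$,
formula~\eqref{eq:d} gives $d=\hc-1$. Here the statement is not new, but we know of no
earlier case-free proof of it. For $m=2$, we obtain the solution of Kumar's problem,
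including the Hermitian pairs.

\begin{cl}\label{cor:sym}
Let $\g=\ka\oplus\p$ be a symmetric pair, and let $2d$ be the least rank on $\p$ of a nonzero
element of $\ka$. Then $1,S,\dots,S^d$ is a basis for $A^\ka$, and $S^{d+1}=0$. If $\ka$ is
simple of Dynkin index one in $\g$, then $d=\hc(\g)-\hc(\ka)$.
\end{cl}

Our starting point is an idea from Panyushev's classification of the nilradicals with a
commutative polarisation~\cite{pa21}. He compares an abelian ideal of a Borel subalgebra
with the Heisenberg algebra attached to a highest root. The ideal can fill at most one half
of the symplectic part, and polarisations are detected by equality. For the Heisenberg
nilradical itself, the ideals that attain equality have dimension $\hc-1$. They correspond to
the shortest Weyl group elements that make the highest root
simple~\cite[Prop.\,3.1]{pa21}. We carry this comparison over to the graded setting
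(Proposition~\ref{prop:cp}). We then show that the powers of $S$ survive exactly until an
abelian subspace becomes large enough to be such a polarisation.

The other ingredients are:
\begin{itemize}
\item the Garland--Lepowsky theorem~\cite{gl}. It shows that $A^{\g_0}$ is spanned by
projectors attached to abelian subspaces; this reduction is due to~\cite{ek,ku08,ku09};
\item Shapovalov's recursive construction of singular vectors~\cite{sh};
\item the elements $1+xs$ of the group algebra of a Weyl group, known from graded Hecke
algebras~\cite{lu} and dynamical Weyl groups~\cite{ev}.
\end{itemize}
The main new step is Proposition~\ref{prop:local}. It reads off all relations between the
projectors from the expansion of the central element of an affine Lie algebra in simple
coroots.

Section~\ref{sect:walls} deals with abelian subspaces, and Section~\ref{sect:sing} with
singular vectors. Theorem~\ref{thm:main} is proved in Section~\ref{sect:inv}. The values of
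$d$ for all symmetric pairs are listed in Section~\ref{sect:compl}.

\underline{Main notation}.
\begin{itemize}
\item[--] $\te$ is a Cartan subalgebra of $\g_0$;
\item[--] $L=\bigoplus_{n\in\BZ}L_n$ is the affine Lie algebra of the grading, with triangular
decomposition $L=\n^-\oplus\hat\te\oplus\n^+$ (see Section~\ref{subs:affine});
\item[--] $\Delta=\Delta^+\sqcup\Delta^-$ is its root system, with simple roots $\ap_i$ and
root spaces $L_\beta$; for a real root $\beta$, we fix $0\ne e_\beta\in L_\beta$;
\item[--] $W$ is its Weyl group, with simple reflections $s_i$ and length function $\ell$;
\item[--] $\rho\in\hat\te^*$ satisfies $\langle\rho,\ap_i^\vee\rangle=1$ for all $i$, and
$\lb_w=w\rho-\rho$;
\item[--] $N(w)=\Delta^+\cap w\Delta^-$;
\item[--] $\cU(\cdot)$ is the enveloping algebra, and $y\mapsto y^\top$ is its antipode.
\end{itemize}

\section{Abelian subspaces and their walls}\label{sect:walls}

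\subsection{The affine Lie algebra of a grading}\label{subs:affine}
Set $L=\bigl(\bigoplus_{n\in\BZ}\g_nt^n\bigr)\oplus\BC K\oplus\BC\partial$, where $K$ is
central, $[\partial,xt^n]=nxt^n$, and
\[
  [xt^i,yt^j]=[x,y]t^{i+j}+i\,\delta_{i+j,0}(x,y)K .
\]
Thus $L_0=\g_0\oplus\BC K\oplus\BC\partial$, and $L_n\simeq\g_n$ for $n\ne0$.
By~\cite[\S\S\,8.5--8.7]{kac}, $L$ is an affine Kac--Moody algebra with Cartan subalgebra
$\hat\te=\te\oplus\BC K\oplus\BC\partial$. Its Chevalley generators $e_i,f_i$ can be chosen
of degrees $\kappa_i\ge0$ and $-\kappa_i$. The $\kappa_i$ are the {\it Kac coordinates}.
They are coprime and their sum is at most $m$, so they lie in $\{0,1\}$ if $m\le 2$.

Every root has a degree. The simple roots of degree $0$ are the simple roots of $\g_0$, and
their coroots lie in $\te$. The imaginary roots are the nonzero integral multiples of
$\delta$, which is a $W$-invariant combination of all $\ap_i$ with positive integral
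coefficients. We have $(\beta,\beta)>0$ for real $\beta$, $(\delta,\Delta)=0$, and
$(\rho,\delta)>0$. The simple coroots form a basis for $\te\oplus\BC K$, and
\begin{equation}\label{eq:K}
  K=\sum_i k_i\ap_i^\vee\qquad\text{with all } k_i\ne0 .
\end{equation}

Recall that $w\in W$ is determined by $N(w)$, that $\#N(w)=\ell(w)$, and that
$\lb_w=-\sum_{\beta\in N(w)}\beta$. If $w\ap_i>0$, then $N(ws_i)=N(w)\sqcup\{w\ap_i\}$. One has
$\ell(s_jw)>\ell(w)$ if and only if $\langle w\rho,\ap_j^\vee\rangle>0$, and then
$N(s_jw)=\{\ap_j\}\sqcup s_jN(w)$.

\subsection{Abelian elements}
Let $\Ab$ be the finite set of all $b\in W$ such that $N(b)$ consists of roots of degree $1$.
For $b\in\Ab$, put $\ah_b=\bigoplus_{\beta\in N(b)}L_\beta\subset L_1$. A root that is a sum
of two elements of $N(b)$ would lie in $N(b)$ and have degree $2$. Hence $\ah_b$ is an abelian
subalgebra of dimension $\ell(b)$. For $m=1$, this is Peterson's encoding of abelian
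ideals~\cite{ko98}. For $m=2$, these elements and their walls are studied
in~\cite{cmp,cmpp}.

\begin{df}
The {\it walls} of $b\in\Ab$ are the roots $b\ap_i$. A wall is {\it outer} if its degree is at
least $2$. We write $b\to a$ if $a=bs_i$ and the wall $b\ap_i$ has degree $1$.
\end{df}

If $b\to a$, then $a\in\Ab$ and $\ell(a)=\ell(b)+1$. Every $a\in\Ab\setminus\{1\}$ arises in
this way.

\begin{lm}\label{lm:walls}
Let $a,b,b'\in\Ab$.
\begin{enumerate}
\item The negative walls of $b$ lie in $-N(b)$. The walls of degree $0$ are precisely the
simple roots $\ap_j$ of $\g_0$ with $\langle\lb_b,\ap_j^\vee\rangle=0$.
\item If $b\to a$, $b'\to a$, and $b\ne b'$, then there is $c\in\Ab$ with $c\to b$ and
$c\to b'$. Both $a$ and $c$ are determined by $b$ and $b'$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) The first claim follows from the definition of $N(b)$. Hence a wall of degree $0$ is a
positive root of $\g_0$. Since $b^{-1}$ takes all such roots to $\Delta^+$, the wall is not a
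sum of two of them, i.e., it is simple. Finally, $\ap_j$ is a wall if and only if
$\langle\rho,b^{-1}\ap_j^\vee\rangle=1$.

(2) Write $a=bs_i=b's_j$. The roots $-a\ap_i$ and $-a\ap_j$ have degree $1$. If $\ap_i+\ap_j$
were a root, then $-a(\ap_i+\ap_j)$ would be an element of $N(a)$ of degree $2$. Hence $s_i$
and $s_j$ commute, and $c=as_is_j$ will do. For uniqueness, note that
$N(a)=N(b)\cup N(b')$ and $N(c)=N(b)\cap N(b')$.
\end{proof}

\subsection{Outer walls and commutative polarisations}
For $z\in L_{-2}$, consider the Kirillov form $\omega_z(x,y)=(z,[x,y])$ on $L_1$. Its kernel is
the centraliser of $z$ in $L_1$, so $\rk\omega_z=\dim[z,L_1]$. If $\omega_z\ne0$, then it
defines a Heisenberg algebra $(L_1/\ker\omega_z)\oplus\BC$. The commutative polarisations of
this algebra are the sums of the centre and a Lagrangian subspace.

\begin{prop}\label{prop:cp}
The number $d$ of Theorem~\ref{thm:main} is the least length of an element of $\Ab$ that has
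an outer wall.
\end{prop}
\begin{proof}
If some $\kappa_i\ge2$, then $1\in\Ab$ has an outer wall. Assume that all $\kappa_i\le1$. Then
$L_{>0}$ is generated by $L_1$. In particular, $L_{-2}\ne0$, and $\omega_z\ne0$ for $z\ne0$.

1) Let $b$ have a wall $\beta$ of degree $n\ge2$. We show that $\ell(b)\ge d$. Let $\ah'$ be the
sum of the root spaces of $L_1$ not contained in $\ah_b$, and put $\ut=\ah'\oplus L_{\ge2}$.
The roots of $\ut$ lie in $b\Delta^+$, where $\beta$ is simple. Hence $e_{-\beta}$ is
orthogonal to $[\ut,\ut]$. Since $L_n=(\ad L_1)^{n-2}L_2$, there are $x_1,\dots,x_{n-2}\in L_1$
such that
\[
  z=(\ad x_1)\cdots(\ad x_{n-2})e_{-\beta}\ne0 .
\]
Both $\ut$ and $[\ut,\ut]$ are ideals of $L_{>0}$, so $z$ is orthogonal to $[\ut,\ut]$, too.
Thus $\ah'$ is an $\omega_z$-isotropic subspace of codimension $\ell(b)$, and
$2d\le\rk\omega_z\le2\ell(b)$.

2) We now find $b$ with an outer wall and $\ell(b)\le d$. The $z$ with $\rk\omega_z\le2d$ form
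a closed cone that is stable under the connected group with Lie algebra $\g_0$. By Borel's
fixed point theorem, it contains a highest weight vector $z$. Then $\rk\omega_z=2d$ and
$z\in L_{-\beta}$, where $\deg\beta=2$ and $(\beta,\ap_j)\le0$ whenever $\kappa_j=0$.

Suppose that $\beta$ is real. Choose $b\in\Ab$ of maximal length such that $(\beta,\gamma)>0$
for all $\gamma\in N(b)$. Then $[z,e_\gamma]\ne0$ for these $\gamma$. Therefore the abelian
subspace $\ah_b$ embeds in $L_1/\ker\omega_z$ as an isotropic subspace, and $\ell(b)\le d$.
As $\beta\notin N(b)$, it is a nonnegative combination of the walls of $b$. Hence
$(\beta,\gamma)>0$ for some wall $\gamma$. By Lemma~\ref{lm:walls}(1), $\gamma$ is neither
negative nor of degree $0$. By the maximality of $b$, it is not of degree $1$. So $\gamma$ is
outer.

Suppose that $\beta$ is imaginary. Then $z$ is $\g_0$-invariant. We claim that $\omega_z$ is
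nondegenerate. The $\g_0$-module $L_1$ is the direct sum of the irreducible modules generated
by the $e_i$ with $\kappa_i=1$. Since $\beta$ involves every simple root, there are at most two
summands. If there are two, then each of the two simple roots occurs once in $\beta$, so both
summands are isotropic. In either case, the claim follows from Schur's lemma. Consequently,
$\ell(b)\le d$ for all $b\in\Ab$. Take $b$ of maximal length. It has no wall of degree $1$.
Since $\delta=b\delta$ is a positive combination of its walls, it has an outer wall.
\end{proof}

By part 1), the element $b$ constructed in part 2) has length exactly $d$. Thus $\ah_b$ gives
a commutative polarisation of the Heisenberg algebra attached to $z$.

\section{On singular vectors attached to walls}\label{sect:sing}

Define operators $\Gamma_w$ on $\hat\te$ by $\Gamma_1=\mathrm{id}$ and
\begin{equation}\label{eq:Gamma}
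  \Gamma_{s_jw}=\frac{1+xs_j}{1+x}\,\Gamma_w\qquad\text{if }\
  x=\langle w\rho,\ap_j^\vee\rangle>0 .
\end{equation}
The following is the well-known Yang--Baxter property, cf.~\cite[\S\,5]{lu}. We include a
proof for completeness.

\begin{lm}\label{lm:YB}
The operator $\Gamma_w$ does not depend on the choice of a reduced expression for $w$.
\end{lm}
\begin{proof}
It suffices to treat a braid move. Let $s,s'$ be the reflections in simple roots $\ap,\ap'$,
with $ss'$ of order $n<\infty$. List the positive roots of this rank two system in angular
order, $\beta_1=\ap$, $\beta_2=s\ap'$, \dots, $\beta_n=\ap'$. Extend the numbering to $\BZ$ by
$\beta_{k+n}=-\beta_k$, and put $x_k=\langle\lb,\beta_k^\vee\rangle$ for $\lb\in\hat\te^*$.
The denominators on the two sides of the move agree, so we have to show that
\[
  \cdots(1+x_3s)(1+x_2s')(1+x_1s)=\cdots(1+x_{n-2}s')(1+x_{n-1}s)(1+x_ns'),
\]
with $n$ factors on each side. The difference is a polynomial in $\lb$ of degree less than $n$.
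It is therefore enough to show that it vanishes on each hyperplane $x_k=0$, $1\le k\le n$.

By symmetry, assume that $2k-1\le n$. On the hyperplane, $x_{k+j}=-x_{k-j}$ for all $j$. Hence
the factors with parameters $x_1,\dots,x_{2k-1}$ multiply to the scalar
$\prod_{j=1}^{k-1}(1-x_j^2)$ on either side. The remaining factors agree: on both sides the
rightmost one involves $s'$, and $x_{2k+j}=x_{n-j}$.
\end{proof}

\begin{lm}\label{lm:indep}
Let $w\in W$ and $I(w)=\{i\mid w\ap_i>0\}$.
\begin{enumerate}
\item If $w\ap_i=\ap_j$, then $\Gamma_w\ap_i^\vee\in\BC\ap_j^\vee$.
\item The vectors $\Gamma_w\ap_i^\vee$, $i\in I(w)$, are linearly independent.
\item $K=\sum_{i\in I(w)}k_i\,\Gamma_w\ap_i^\vee$.
\end{enumerate}
\end{lm}
\begin{proof}
If $i\notin I(w)$, then $w$ has a reduced expression ending in $s_i$. The rightmost factor of
$\Gamma_w$ is then $(1+s_i)/2$, so $\Gamma_w\ap_i^\vee=0$. Since $\Gamma_wK=K$,
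Eq.~\eqref{eq:K} yields (3). If $w\ap_i=\ap_j$, then $i\notin I(s_jw)$. Hence
$(1+s_j)\Gamma_w\ap_i^\vee=2\Gamma_{s_jw}\ap_i^\vee=0$, which is (1).

We prove (2) by induction, using~\eqref{eq:Gamma}. If $x>1$, then $1+xs_j$ is invertible and
$I(s_jw)=I(w)$. If $x=1$, then $\ap_j=w\ap_i$ for some $i$, and
$I(s_jw)=I(w)\setminus\{i\}$. By (1) and the induction hypothesis, the kernel of $1+s_j$ is
spanned by $\Gamma_w\ap_i^\vee$. So the images of the other vectors stay independent.
\end{proof}

Let $M(\lb)$ be the Verma module over $L$ with highest weight vector $v$. A nonzero weight
vector is {\it singular} if it is killed by $\n^+$. Using the adjoint action on $L$, define
\[
  \pr: M(\lb)\otimes L\to L,\qquad \pr(yv\otimes z)=y^\top{\cdot}z
  \quad (y\in\cU(\n^-)).
\]
This map vanishes on $\n^-{\cdot}(M(\lb)\otimes L)$.

\begin{prop}\label{prop:sing}
Suppose that $\beta=w\ap_i>0$ and that the root spaces $L_\gamma$, $\gamma\in N(ws_i)$,
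commute with each other. Then $M(\lb_w)$ has a singular vector $u$ of weight $\lb_w-\beta$
such that
\[
  \pr(u\otimes e_\beta)=\Gamma_w\ap_i^\vee .
\]
\end{prop}
\begin{proof}
It is enough to obtain the equality up to a nonzero factor. For $w=1$, take $u=f_iv$.

Suppose that $(w',i)$ satisfies the hypothesis, where $w'=s_jw$ and
$x=\langle w\rho,\ap_j^\vee\rangle\ge1$. Then $\ell(w's_i)=\ell(w)+2$ and
$N(w's_i)=\{\ap_j\}\sqcup s_jN(ws_i)$. Hence $(w,i)$ satisfies the hypothesis, too. Let
$u\in M=M(\lb_w)$ be given by induction. Write $\{e,h,f\}=\{e_j,\ap_j^\vee,f_j\}$ and
$\beta'=s_j\beta$. Since $\ap_j,\beta'\in N(w's_i)$, we have $[e,e_{\beta'}]=0$. Thus
$e_{\beta'}$ is the highest vector of an irreducible $\mathfrak{sl}_2$-module $Z\subset L$, of
highest weight $r=-\langle\beta,h\rangle\ge0$. Its lowest vector is $e_\beta$.

The $h$-weights of $v$ and $u$ are $x-1$ and $x+r-1$. Hence $v'=f^xv$ and $u'=f^{x+r}u$ are
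singular, and $v'$ generates a submodule $M'\simeq M(\lb_{w'})$. As $M/M'$ is a sum of
finite-dimensional $\mathfrak{sl}_2$-modules, $u'\in M'$. Its weight is $\lb_{w'}-\beta'$. Let
$\pr'$ be the map $\pr$ for $(M',v')$. We compare $\pr'(u'\otimes e_{\beta'})$ with
$\pr(u\otimes e_\beta)$ in two steps.

1) Put $F=\BC[f]u$ and $F'=\BC[f]u'$. By the Clebsch--Gordan rule, the finite-dimensional
module $(F/F')\otimes Z$ has a highest vector of $h$-weight $x-1$. The $h$-weights of
$F'\otimes Z$ are at most $-x-1$. So this vector lifts to a vector $\xi\in F\otimes Z$ of the
same $h$-weight with $e\xi=0$. Moreover, $\xi\notin f(F\otimes Z)$ and
$f^x\xi\in F'\otimes Z$.

The space of $h$-weight $x-1$ in $(F\otimes Z)/f(F\otimes Z)$ is spanned by
$u\otimes e_\beta$. The space of $h$-weight $-x-1$ in $F'\otimes Z$ is spanned by
$u'\otimes e_{\beta'}$. Finally, $f$ is injective on $F\otimes Z$. Therefore
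\begin{equation}\label{eq:xi}
  \pr(\xi)\in\BC^\times\pr(u\otimes e_\beta),\qquad
  f^x\xi\in\BC^\times\,u'\otimes e_{\beta'} .
\end{equation}

2) Let $\m\subset\n^-$ be the sum of the root spaces other than $\BC f$. Then
\[
  M\otimes L=(\BC[f]v\otimes L)\oplus\m{\cdot}(M\otimes L),
\]
and both summands are $\mathfrak{sl}_2$-stable. There is a similar decomposition of
$M'\otimes L$, with $v'$ in place of $v$, and the inclusion $M'\subset M$ respects the
summands. Let $\eta$ be the first component of $\xi$. Then $\pr(\xi)=\pr(\eta)$ and
$\pr'(f^x\xi)=\pr'(f^x\eta)$.

As $\eta$ has weight $\lb_w$, we can write $\eta=v\otimes y+\tau\,fv\otimes e$ with
$y\in\hat\te$ and $\tau\in\BC$. The equation $e\eta=0$ means that $\ap_j(y)=\tau(x-1)$. Hence
\begin{align*}
 f^x\eta&=f^xv\otimes(y-x\tau h)+\tau f^{x+1}v\otimes e
   +x\bigl(\ap_j(y)-\tau(x-1)\bigr)f^{x-1}v\otimes f\\
  &=v'\otimes(y-x\tau h)+\tau\,fv'\otimes e .
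\end{align*}
Set $\psi=\pr(\eta)=y+\tau h$. Then $\ap_j(\psi)=\tau(x+1)$, and
\[
  \pr'(f^x\eta)=\psi-x\tau h=\frac{1+xs_j}{1+x}\,\psi .
\]
Together with~\eqref{eq:Gamma} and~\eqref{eq:xi}, this completes the induction.
\end{proof}

\section{On the invariants of the chiral ring}\label{sect:inv}

\subsection{Projectors}
Put $U=L_{-1}\simeq\g_1^*$ and $U^*=L_1\simeq\g_{-1}^*$, with dual bases $\{u_\nu\}$ and
$\{u^\nu\}$. Then $\Lambda=\bigwedge U\otimes\bigwedge U^*$ is bigraded. Let $B$ be the
quotient of $\bigwedge U$ by the coordinates of $[X,X]$, that is, by the ideal generated by the
forms $\omega_z$. Define $B'$ in the same way from $\bigwedge U^*$ and $[Y,Y]$.

The standard cochain complex shows that $B^k$ is the part of degree $-k$ of the graded
cohomology $H^k(L_{>0})$. The Garland--Lepowsky theorem~\cite[Theorem\,8.6]{gl} states that
$H^k(L_{>0})$ is the direct sum of the irreducible $L_0$-modules $V_w$ of highest weight $\lb_w$,
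where $w$ runs over the elements of length $k$ such that all roots in $N(w)$ have positive
degree. Consequently,
\[
  B^k\simeq\bigoplus_{b\in\Ab,\ \ell(b)=k}V_b,\qquad
  B'^{\,k}\simeq\bigoplus_{b\in\Ab,\ \ell(b)=k}V_b^* .
\]

The weight $\lb_b$ occurs once in $\bigwedge U$, with weight vector
$v_b=\bigwedge_{\beta\in N(b)}e_{-\beta}$. Indeed, a second monomial of this weight would give
an equality between a nonempty sum of roots from $b\Delta^-$ and a sum of roots from
$b\Delta^+$. So we regard $V_b$ as an isotypic $\g_0$-component of $\bigwedge^{\ell(b)}U$. Let
$P_b$ be the projector onto it, extended by zero to the other degrees. Put $P=\sum_bP_b$ and
$C=\bigoplus_kC^k=\operatorname{Im}P$.

Let $\esi(u)$ denote exterior multiplication by $u\in U$, and $\iota(u^*)$ contraction with
$u^*\in U^*$. The kernel of $P$ is the ideal defining $B$, and $C$ is the annihilator of the
ideal defining $B'$. Hence
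\begin{equation}\label{eq:P}
  P\esi(u)P=P\esi(u),\qquad \iota(u^*)C\subset C .
\end{equation}

\begin{lm}\label{lm:select}
Let $a,b\in\Ab$, and regard $V_a,V_b$ as $\g_0$-modules.
\begin{enumerate}
\item If $V_a\simeq V_b$, then $a=b$.
\item If $\ell(a)=\ell(b)$ and $V_a$ occurs in $\g_0\otimes V_b$, then $a=b$.
\item If $\ell(a)=\ell(b)+1$, then $V_a$ occurs in $U\otimes V_b$ if and only if $b\to a$. In
this case it occurs once, and
\[
  \sum_\nu P_a\esi(u_\nu)P_b\,\iota(u^\nu)=n_{ab}P_a\qquad\text{with } n_{ab}\ne0 .
\]
\end{enumerate}
\end{lm}
\begin{proof}
The weights $a\rho$ and $b\rho$ have the same square length. In (1), they differ by a multiple
of $\delta$, which must be zero since $(b\rho,\delta)>0$.

In (2) and (3), an occurrence of $V_a$ forces $a\rho=b\rho-\beta$, where $-\beta$ is a
$\hat\te$-weight of $\g_0$ or $U$. The multiplicity of $V_a$ is at most that of $-\beta$. If
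$\beta\ne0$, then $2(\rho,b^{-1}\beta)=(\beta,\beta)$. This excludes imaginary roots, and for a
real root it means that $b^{-1}\beta$ is a simple root $\ap_i$. Then $a=bs_i$. This is
impossible in (2), and gives $b\to a$ with multiplicity at most one in (3).

Conversely, if $b\to a$, then $v_a=\pm e_{-\beta}\wedge v_b$. Hence the maps
$\sum_\nu u_\nu\otimes P_b\,\iota(u^\nu):V_a\to U\otimes V_b$ and
$P_a\circ\wedge:U\otimes V_b\to V_a$ are nonzero. By multiplicity one, so is their composite.
\end{proof}

We identify the component of bidegree $(k,k)$ of $B\otimes B'$ with $\End C^k$, using the
natural pairing multiplied by $(-1)^{k(k-1)/2}$. Multiplication by $u\otimes u^*$ then becomes
$T\mapsto P\esi(u)T\iota(u^*)P$. By Lemma~\ref{lm:select}(1), the $P_b$, $b\in\Ab$, form a basis
for $(B\otimes B')^{\g_0}$.

We have $S=\sum_\nu u_\nu\otimes u^\nu$, and the coordinates of $[X,Y]$ span the space of the
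elements $\sum_\nu[z,u_\nu]\otimes u^\nu$, $z\in\g_0$. Let $J$ be the invariant part of the
ideal that they generate in $B\otimes B'$. By complete reducibility,
\[
  A^{\g_0}=(B\otimes B')^{\g_0}/J .
\]

\subsection{The relations}
Fix $b\in\Ab$ of length $k$. Let $\cE_b$ be the space of $\g_0$-equivariant linear maps
$U\to\Hom(V_b,C^{k+1})$. By Lemma~\ref{lm:select}(3), it has the basis
\[
  E_{ab}(u)=P_a\esi(u)P_b\qquad(b\to a).
\]
Put $E_b=\sum_aE_{ab}$, so that $E_b(u)=P\esi(u)P_b$. Let $\cQ_b$ be the space of equivariant
maps $q:\g_0\to\End V_b$. Using dual bases $\{z_l\}$, $\{z^l\}$ of $\g_0$, set
\[
  E_q(u)=\sum_lP\esi([z_l,u])\,q(z^l),\qquad
  \cR_b=\{E_q\mid q\in\cQ_b\}\subset\cE_b .
\]
Finally, write $\overline E=\sum_\nu E(u_\nu)\iota(u^\nu)P$ for $E\in\cE_b$. Then
\begin{equation}\label{eq:bar}
  \overline{E_{ab}}=n_{ab}P_a,\qquad \overline{E_b}=S{\cdot}P_b,\qquad
  J=\sum_{b\in\Ab}\overline{\cR_b} .
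\end{equation}
For the last equality, note that the part of $J$ of bidegree $(k+1,k+1)$ is the image of
$(\g_0\otimes\End C^k)^{\g_0}$. By Lemma~\ref{lm:select}(2), this space is
$\bigoplus_{\ell(b)=k}\cQ_b$.

\begin{prop}\label{prop:local}
Let $b\in\Ab$.
\begin{enumerate}
\item $\cE_b=\cR_b+\BC E_b$.
\item If $b$ has an outer wall, then $\cR_b=\cE_b$.
\item If $b$ has no outer wall, then there is a linear form $\pi_b$ on $\cE_b$ with kernel
$\cR_b$ such that $\pi_b(E_b)=1$. All the numbers $p_{ab}=\pi_b(E_{ab})$ are nonzero.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\te_b\subset\te$ be the span of the coroots of the walls of $b$ of degree $0$. Let
$v^*\in V_b^*$ be the weight vector dual to $v_b$. For $q\in\cQ_b$, define $\mu_q\in\te^*$ by
$\mu_q(z)=\langle v^*,q(z)v_b\rangle$. By the multiplicity theorem of Parthasarathy, Ranga Rao,
and Varadarajan~\cite[Theorem\,2.1]{prv}, the map $q\mapsto\mu_q$ identifies $\cQ_b$ with the
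space of zero weight vectors in $\g_0^*$ killed by $e_j^{\langle\lb_b,\ap_j^\vee\rangle+1}$ for
all simple roots $\ap_j$ of $\g_0$. By Lemma~\ref{lm:walls}(1), this space is the annihilator
of $\te_b$.

Let $\mu$ be any linear form on $\te\oplus\BC K$ that vanishes on $\te_b$. Take $q\in\cQ_b$ with
$\mu_q=\mu|_\te$, and extend $q$ to $\g_0\oplus\BC K$ by $q(K)=\mu(K)\,\mathrm{id}$. The
operator $\Omega_q=\sum_l\ad z_l\otimes q(z^l)$ on $U\otimes V_b$ is equivariant. For $b\to a$,
it acts on the copy of $V_a$ by a scalar $\sigma_a(q)$, and $E_q=\sum_a\sigma_a(q)E_{ab}$. We
compute these scalars.

Write $a=bs_i$ and $\beta=b\ap_i$. Since $\ah_a$ is abelian, Proposition~\ref{prop:sing}
provides a singular vector $yv\in M(\lb_b)$ of weight $\lb_a$, with $y\in\cU(\n^-)$ and
$y^\top{\cdot}e_\beta=\Gamma_b\ap_i^\vee$. As $y$ has degree $-1$, we can write
$y=\sum_\nu u_\nu y_\nu$ with $y_\nu\in\cU(\n^-\cap\g_0)$. The image of $yv$ in the generalised
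Verma module $\cU(L)\otimes_{\cU(L_{\ge0})}V_b$ is
\[
  \zeta=\sum_\nu u_\nu\otimes y_\nu v_b\in U\otimes V_b .
\]
It has weight $\lb_a$ and is killed by $\n^+\cap\g_0$. Hence $\Omega_q\zeta=\sigma_a(q)\zeta$.

Put $c_a=\langle e_\beta\otimes v^*,\zeta\rangle$. In $L$, we have
$[u,e_\beta]=\sum_l(e_\beta,[z_l,u])z^l-(u,e_\beta)K$ for $u\in U$. Therefore
\begin{align*}
 c_a\bigl(\sigma_a(q)-\mu(K)\bigr)
  &=\sum_\nu\langle v^*,q([u_\nu,e_\beta])\,y_\nu v_b\rangle\\
  &=\mu\Bigl(\sum_\nu y_\nu^\top{\cdot}[u_\nu,e_\beta]\Bigr)
   =-\mu(y^\top{\cdot}e_\beta)=-\mu(\Gamma_b\ap_i^\vee).
\end{align*}
The second equality holds because $q$ is equivariant and $v^*$ vanishes on
$(\n^-\cap\g_0)V_b$.

By Lemma~\ref{lm:indep}(1),(2), the vectors $\Gamma_b\ap_{i'}^\vee$ attached to the walls
$b\ap_{i'}$ of degree $0$ form a basis for $\te_b$. Those attached to the walls of positive
degree are then independent modulo $\te_b$. In particular, $\mu(\Gamma_b\ap_i^\vee)\ne0$ for
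some $\mu$, whence $c_a\ne0$. Setting $\psi_a=c_a^{-1}\Gamma_b\ap_i^\vee$, we obtain
\begin{equation}\label{eq:key}
  \mu(K)E_b-E_q=\sum_{a:\,b\to a}\mu(\psi_a)E_{ab} .
\end{equation}
The $\psi_a$ are independent modulo $\te_b$, so the values $\mu(\psi_a)$ can be prescribed
arbitrarily. This proves (1).

We now use Lemma~\ref{lm:indep}(3) and the fact that all $k_i$ are nonzero. If $b$ has an outer
wall, then $K$ is not in the span of $\te_b$ and the $\psi_a$. We may then require
$\mu(K)=0$ as well, which proves (2).

If $b$ has no outer wall, then $K\equiv\sum_ap_{ab}\psi_a\pmod{\te_b}$ with all $p_{ab}\ne0$.
Define $\pi_b(E_{ab})=p_{ab}$. By~\eqref{eq:key}, we have
$\mu(K)\pi_b(E_b)-\pi_b(E_q)=\mu(K)$. Since $q$ and $\mu(K)$ vary independently,
$\pi_b(E_b)=1$ and $\pi_b(\cR_b)=0$. Together with (1), this proves (3).
\end{proof}

The forms $\pi_b$ for different $b$ are compatible in the following sense.

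\begin{lm}\label{lm:square}
Let $c\to b\to a$ and $c\to b'\to a$ with $b\ne b'$. If $b$ and $c$ have no outer walls, then
$n_{ab'}\,p_{ab}=n_{bc}\,p_{b'c}$.
\end{lm}
\begin{proof}
Define $\Theta:\cE_c\to\cE_b$ by
\[
  (\Theta E)(u)=-\sum_\nu P\esi(u_\nu)E(u)\iota(u^\nu)P_b .
\]
By~\eqref{eq:P} and the anticommutativity of the operators $\esi(u)$, we have
$\Theta E_c=n_{bc}E_b$. In the same way, $\Theta E_q=E_{q'}$ for $q\in\cQ_c$, where
$q'(z)=\sum_\nu P\esi(u_\nu)q(z)\iota(u^\nu)P_b$. Here $q'\in\cQ_b$ by
Lemma~\ref{lm:select}(2). Hence
\begin{equation}\label{eq:Theta}
  \pi_b\circ\Theta=n_{bc}\,\pi_c .
\end{equation}

Next, $c$ is the only element with $c\to b$ and $c\to b'$. By~\eqref{eq:P} and
Lemma~\ref{lm:select}(3), it follows that
\[
  P_{b'}\esi(u)P_c\,\iota(u^\nu)P_b=P_{b'}\esi(u)\iota(u^\nu)P_b
  =-P_{b'}\iota(u^\nu)\esi(u)P_b ,
\]
where the last step uses $P_{b'}P_b=0$. Consequently,
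\[
  (\Theta E_{b'c})(u)=\Bigl(\sum_\nu P\esi(u_\nu)P_{b'}\iota(u^\nu)\Bigr)\esi(u)P_b
  =\sum_{a':\,b'\to a'}n_{a'b'}P_{a'}\esi(u)P_b .
\]
Only $a'=a$ contributes, so $\Theta E_{b'c}=n_{ab'}E_{ab}$. It remains to
apply~\eqref{eq:Theta} to $E_{b'c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\leavevmode\par
{\bf I.} {\it $S$ generates $A^{\g_0}$.} If $b\to a$, then Proposition~\ref{prop:local}(1)
and~\eqref{eq:bar} show that $n_{ab}P_a\in\BC\,S{\cdot}P_b+J$. By induction, $P_a$ is a multiple
of $S^{\ell(a)}$ modulo $J$.

{\bf II.} {\it $S^d\ne0$.} By Proposition~\ref{prop:cp}, the elements of length less than $d$
have no outer walls. Define a linear form $\varphi$ on the span of the $P_a$ with
$\ell(a)\le d$ by $\varphi(1)=1$ and
\[
  \varphi(P_a)=\frac{p_{ab}}{n_{ab}}\,\varphi(P_b)\qquad(b\to a).
\]
We check by induction that this does not depend on $b$. Suppose that also $b'\to a$, and take
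$c$ as in Lemma~\ref{lm:walls}(2). By Lemma~\ref{lm:square},
\[
  \frac{p_{ab}}{n_{ab}}\,\varphi(P_b)
  =\frac{p_{ab}\,p_{bc}}{n_{ab}\,n_{bc}}\,\varphi(P_c)
  =\frac{p_{bc}\,p_{b'c}}{n_{ab}\,n_{ab'}}\,\varphi(P_c),
\]
which is symmetric in $b$ and $b'$.

By~\eqref{eq:bar}, we have $\varphi(\overline E)=\pi_b(E)\varphi(P_b)$ whenever $\ell(b)<d$ and
$E\in\cE_b$. Taking $E\in\cR_b$, we see that $\varphi$ vanishes on $J$ in all bidegrees $(k,k)$
with $k\le d$. Taking $E=E_b$, we get $\varphi(S{\cdot}P_b)=\varphi(P_b)$, and so
$\varphi(S^k)=1$ for $k\le d$. Hence $S^d\ne0$ in $A$. In view of part I, we also have in $A$
\begin{equation}\label{eq:Pb}
  P_b=\varphi(P_b)\,S^{\ell(b)}\quad\text{with }\ \varphi(P_b)\ne0\qquad(\ell(b)\le d).
\end{equation}

{\bf III.} {\it $S^{d+1}=0$.} By Proposition~\ref{prop:cp}, some $b$ of length $d$ has an outer
wall. Then $E_b\in\cR_b$ by Proposition~\ref{prop:local}(2), that is, $S{\cdot}P_b=0$ in $A$.
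Now~\eqref{eq:Pb} gives $S^{d+1}=0$.
\end{proof}

\section{Some complements}\label{sect:compl}

\subsection{The trivial grading}
Let $m=1$, let $\theta$ be the highest root of $\g$, and let $\n_\theta$ be the Heisenberg
nilradical, so that $\dim\n_\theta=2\hc-3$. The minimum in~\eqref{eq:d} is attained at
$z=e_\theta$, and $[e_\theta,\g]=\n_\theta\oplus\BC\theta^\vee$. Hence $d=\hc-1$, and
Theorem~\ref{thm:main} becomes the original conjecture of~\cite{cdsw}.

In part 2) of the proof of Proposition~\ref{prop:cp}, we now have $\beta=2\delta-\theta$. The
condition imposed there on $b$ says that the corresponding abelian ideal lies in $\n_\theta$.
Its dimension is $\hc-1$. Thus the ideals that produce the relation $S^{\hc}=0$ in our proof
are commutative polarisations of $\n_\theta$, as in~\cite[Prop.\,3.1]{pa21}.

\subsection{Symmetric pairs}
Let $m=2$, $\ka=\g_0$, and $\p=\g_1$. A nonzero central element of $\ka$ is invertible on $\p$.
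Hence, unless $\ka$ is abelian, the minimum in~\eqref{eq:d} is attained at the highest root
vector $z$ of a simple ideal $\ka'\subset\ka$. If $\ka'$ has Dynkin index one, then $z$ lies in
the minimal nilpotent orbit of $\g$, and
\[
  \dim[z,\p]=\dim[z,\g]-\dim[z,\ka']=2\bigl(\hc(\g)-\hc(\ka')\bigr).
\]
This completes the proof of Corollary~\ref{cor:sym}.

The ideals of larger index occur for $(\mathfrak{sl}_n,\mathfrak{so}_n)$, for the factors
$\mathfrak{so}_3$ of orthogonal pairs, and for the short root $\mathfrak{sl}_2$ in
$\mathsf G_2$. In these cases, the rank of $z$ is read off from $\p=S^2_0\BC^n$,
$\BC^p\otimes\BC^q$, and $\BC^2\otimes\BC^4$, respectively. The resulting values are listed
below, where $p\le q$.

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{>{$}c<{$}>{$}c<{$}>{$}c<{$}|>{$}c<{$}>{$}c<{$}>{$}c<{$}|>{$}c<{$}>{$}c<{$}>{$}c<{$}}
\g&\ka&d&\g&\ka&d&\g&\ka&d\\ \hline
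\mathfrak{sl}_{p+q}&\mathfrak{sl}_p+\mathfrak{sl}_q+\BC&p&
 \mathsf E_6&\mathfrak{sp}_8&7&\mathsf E_7&\mathsf E_6+\BC&6\\
\mathfrak{sl}_n&\mathfrak{so}_n&n-1&
 \mathsf E_6&\mathfrak{sl}_6+\mathfrak{sl}_2&6&\mathsf E_8&\mathfrak{so}_{16}&16\\
\mathfrak{sl}_{2n}&\mathfrak{sp}_{2n}&n-1&
 \mathsf E_6&\mathfrak{so}_{10}+\BC&4&\mathsf E_8&\mathsf E_7+\mathfrak{sl}_2&12\\
\mathfrak{so}_{p+q}&\mathfrak{so}_p+\mathfrak{so}_q&p&
 \mathsf E_6&\mathsf F_4&3&\mathsf F_4&\mathfrak{sp}_6+\mathfrak{sl}_2&5\\
\mathfrak{so}_{2n}&\mathfrak{gl}_n&n-2&
 \mathsf E_7&\mathfrak{sl}_8&10&\mathsf F_4&\mathfrak{so}_9&2\\
\mathfrak{sp}_{2n}&\mathfrak{gl}_n&n&
 \mathsf E_7&\mathfrak{so}_{12}+\mathfrak{sl}_2&8&
 \mathsf G_2&\mathfrak{sl}_2+\mathfrak{sl}_2&2\\
\mathfrak{sp}_{2p+2q}&\mathfrak{sp}_{2p}+\mathfrak{sp}_{2q}&p&&&&&&
\end{tabular}
\end{center}

\begin{ex}
Consider the grading of $\mathsf E_8$ with $m=3$, $\g_0=\mathfrak{sl}_9$, and
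$\g_1=\g_{-2}=\bigwedge^3\BC^9$. The bracket on $\g_1$ is the exterior product, and a highest
weight vector $z$ is decomposable. Hence $\dim[z,\g_1]=\dim\bigwedge^3\BC^6=20$, and
$A^{\g_0}=\BC[S]/(S^{11})$.
\end{ex}

\end{document}
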